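\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\MI}{\mathsf{I}}

\title{A spectral characterization of Gaussian systems\\ whose ergodic self-joinings are Gaussian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine which stationary Gaussian processes can be coupled to themselves, in a stationary and ergodic way, only through Gaussian couplings. These are the GAG systems of Lema\'nczyk, Parreau and Thouvenot. We prove that the property holds if and only if the spectral measure is singular to each of its nonzero translates. All weakly mixing self-couplings are Gaussian if and only if the spectral measure is singular to all but countably many translates. We also prove that a mixing multivariate process is Gaussian as soon as each component is a Gaussian process with singular spectrum. The results hold for fields on $\Z^\nu$, and they imply that jointly ergodic Berry random waves are jointly Gaussian. The proofs use information inequalities on finite windows and do not rely on the Foia\c{s}--Str\u{a}til\u{a} theorem.
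\end{abstract}

\section{Introduction}\label{sec:intro}

A multivariate time series whose components are Gaussian processes need not be a Gaussian process. For example, multiplying the terms of a Gaussian white noise by independent random signs gives a second white noise, and the pair is stationary and mixing but not Gaussian. Joint Gaussianity is therefore usually imposed as a separate assumption. In ergodic theory, stationary couplings are called joinings \citep{F67}. The self-joinings of a process determine its factors and its centralizer, so it is useful to know when they are all Gaussian.

\citet{FS68} showed that an ergodic process with a continuous spectral measure carried by a symmetrized Kronecker set must be Gaussian. \citet{T87} used this to describe the self-joinings and factors of such processes. \citet{LPT00} then introduced the class of \emph{GAG} automorphisms, the ergodic Gaussian automorphisms all of whose ergodic self-joinings are Gaussian. They described the factors and centralizer of a GAG automorphism and decided when it is disjoint from another Gaussian automorphism. They also showed that every Gaussian automorphism with simple spectrum is GAG. See \citet{KL20} for a survey.

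This theory leaves open the question of which spectral measures it applies to. \citet{P23} observes that its results all rest on the Foia\c{s}--Str\u{a}til\u{a} theorem. He extends that theorem to independent Helson sets and, under Carleman's moment condition, to independent compact sets. Both independence of the support and simplicity of the spectrum restrict additive relations of every length among the frequencies. Neither can hold when the covariances decay like a power, because a convolution power of the spectral measure is then absolutely continuous. To our knowledge, no necessary and sufficient condition for the GAG property has been available.

In this article we give such a condition. For a continuous spectral measure $\sigma$, let $A(\sigma)$ be the set of $t$ for which $\sigma$ and its translate $\sigma*\delta_t$ are not mutually singular. Theorem~\ref{thm:joinings} establishes the following equivalences, the last one for mixing processes.
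\begin{center}
\begin{tabular}{lcl}
All ergodic self-joinings are Gaussian & $\iff$ & $A(\sigma)=\{0\}$.\\
All weakly mixing self-joinings are Gaussian & $\iff$ & $A(\sigma)$ is countable.\\
All mixing self-joinings are Gaussian & $\iff$ & $\sigma$ is singular.
\end{tabular}
\end{center}
The role of translates as an obstruction is due to \citet{LP99} and \citet{LPT00}, and we claim no novelty for necessity in the first line. Our main contribution is that there is no other obstruction.

Section~\ref{sec:examples} fixes notation and constructs non-Gaussian couplings. Section~\ref{sec:main} develops a general criterion for joint Gaussianity. We apply it to self-joinings in Section~\ref{sec:joinings}, and to random waves and clipped series in Section~\ref{sec:waves}. The longer proofs are in the Appendix.

\section{Non-Gaussian couplings of Gaussian series}\label{sec:examples}

Modulation gives the basic example. Let $\Xi$ be an ergodic circular complex Gaussian series, let $t$ be irrational, and let $z$ be independent of $\Xi$ and uniform on the unit circle. Put
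\[
X_n=\operatorname{Re}\Xi_n,\qquad Y_n=\operatorname{Re}(z e^{2\pi i nt}\,\Xi_n).
\]
Each series is Gaussian, and the pair is stationary and ergodic. The two series are uncorrelated but dependent, so the pair is not Gaussian. Here part of the spectrum of $Y$ is a translate of part of the spectrum of $X$, and the conditional covariance of $X_n$ and $Y_n$ given $z$ oscillates at frequency $t$.

To state the general form of this example, fix $\nu\ge1$, let $\T=(\R/\Z)^\nu$, and write $e_n(x)=e^{2\pi i n\cdot x}$. A \emph{system} is a probability space $\Omega$ with a measure preserving action $(T_n)_{n\in\Z^\nu}$. Its Kronecker $\sigma$-field $\cK$ is generated by the eigenfunctions, including the invariant functions. The spectral measure $\mu_f$ of $f\in L^2(\Omega)$ is defined by $\E[(f\circ T_n)\bar f]=\int e_n\,d\mu_f$. The map $e_n\mapsto f\circ T_n$ extends to an isometry $p\mapsto f[p]$ from $L^2(\mu_f)$ into $L^2(\Omega)$. The spectral projection onto a Borel set $E$ is $\pi_Ef=f[1_E]$.

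We call a real $X\in L^2(\Omega)$ a \emph{Gaussian element} if the field $X_n=X\circ T_n$ is centered Gaussian. Then $\pi_EX$ is also a Gaussian element whenever $E=-E$. The system generated by $X$ is weakly mixing when $\mu_X$ is continuous, and mixing when $\widehat{\mu_X}$ vanishes at infinity \citep{CFS82}. A \emph{self-joining of order $m$} of the Gaussian field with spectral measure $\sigma$ is the system generated by $m$ Gaussian elements, each with spectral measure $\sigma$. It is \emph{Gaussian} if the $m$ fields are jointly Gaussian.

For a symmetric probability measure $\sigma$ on $\T$, define
\[
\rho_t=\sigma\wedge(\sigma*\delta_t),\qquad \alpha(t)=\rho_t(\T),\qquad
A=A(\sigma)=\{\alpha>0\},\qquad A_c=\{\alpha\ge c\}.
\]
The set $A$ is symmetric and contains $0$. The next result shows that any process with spectrum in $A$ can play the part of the oscillation above.

\begin{proposition}\label{prop:converse}
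Suppose that a system $\Omega_0$ carries a real function $\zeta\neq0$ in $L^2$, of mean zero, with $\mu_\zeta$ carried by $A(\sigma)$. Then the Gaussian field with spectral measure $\sigma$ has a non-Gaussian self-joining of order two. This self-joining is a factor of the product of $\Omega_0$ with two independent copies of the field.
\end{proposition}
\begin{proof}
See Appendix~\ref{app:converse}.
\end{proof}

\section{Marginally Gaussian fields}\label{sec:main}

Throughout this section $\sigma$ is a symmetric probability measure satisfying
\begin{equation}\label{eq:H}
(\sigma*\sigma)(A)=0 .
\end{equation}
Since $0\in A$, this forces $\sigma$ to be continuous. Our plan is to split the frequencies into blocks according to the local mass of $\sigma$. In a limit, the contributions of the blocks become martingale differences, each either small or conditionally Gaussian. We then identify the sum of their conditional variances.

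\subsection{Finite windows}

For even $N$, let $\Lambda=\{0,\dots,N-1\}^\nu$, identified with $(\Z/N\Z)^\nu$. For $k\in\Lambda$, let $I_k\subset\T$ be the cube of points whose coordinates round to those of $k/N$, with ties rounded to the even numerator. These cubes partition $\T$, and $I_{-k}=-I_k$. Put
\[
\sigma_k=\sigma(I_k),\qquad \alpha_N(t)=\sum_{k}\min(\sigma_k,\sigma_{k-t}),\quad t\in\Lambda .
\]
On $\C^\Lambda$ we use the inner product $\langle a,b\rangle=N^{-\nu}\sum_n a_n\bar b_n$ and its norm $|a|$. For a random vector we write $\|u\|^2=\E|u|^2$. Products and functions of vectors are taken entrywise. For $F\subset\Lambda$, let $\Pi_F$ be the projection onto the span of the characters $\chi_k(n)=e^{2\pi i k\cdot n/N}$, $k\in F$. For $f\in L^2(\Omega)$, let $f^\Lambda=(f\circ T_n)_{n\in\Lambda}$. Constants $C$ never depend on $N$.

\begin{lemma}\label{lem:window}
\emph{(a)} For $0<c\le1$, the set $A_c$ is compact. Each neighborhood of $A_c$ contains $\{t/N:\alpha_N(t)\ge c\}$ for all large $N$.

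\emph{(b)} If $\mu_f(I_k)\le\tau$ for all $k$, then $\E|\langle f^\Lambda,a\rangle|^2\le C\tau|a|^2$ for all $a\in\C^\Lambda$.

\emph{(c)} If $\mu_f$ is carried by $\bigcup_{k\in B}I_k$ and $F=B+\{-R,\dots,R\}^\nu$ with $R\ge1$, then $\|f^\Lambda-\Pi_Ff^\Lambda\|^2\le C\|f\|^2/R$.
\end{lemma}

The next lemma says that a vector carrying little information about a Gaussian field is nearly uncorrelated with it. It is a version of the inequality of \citet{RZ16} and \citet{XR17}. We write $\MI$ for mutual information.

\begin{lemma}\label{lem:info}
Let $Z$ be a Gaussian element with $\mu_Z(I_k)\le\tau$ for all $k$, and let $h:\R\to\C$ be $1$-Lipschitz. For every square integrable random vector $\psi\in\C^\Lambda$, possibly defined on an extension of $\Omega$,
\[
\big|\E\langle h(Z^\Lambda)-\E h(Z),\psi\rangle\big|\le C\{\tau\,\MI(Z^\Lambda;\psi)\}^{1/2}\,\|\psi\|.
\]
\end{lemma}
Both lemmas are proved in Appendix~\ref{app:window}.

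\subsection{Limit system and frequency blocks}

Fix a nonprincipal ultrafilter on the even integers. From now on, $\lim$ and $o(\cdot)$ are taken along this ultrafilter, and statements involving $N$ need only hold on a set belonging to it. Give $\Lambda$ the uniform distribution, and let $\Omega^*$ be the ultraproduct of the probability spaces $\Omega\times\Lambda$ \citep{L75,ES12}.

An \emph{array} is a sequence $u=(u_N)$ of random vectors $u_N:\Omega\to\C^\Lambda$ with $\|u_N\|$ bounded. Viewed as a sequence of functions on $\Omega\times\Lambda$, it has a limit $u^*\in L^2(\Omega^*)$, with $\|u^*\|\le\lim\|u_N\|$. We use two standard facts: the passage to the limit commutes with continuous functions of finitely many arrays, and it commutes with expectations of uniformly integrable sequences.

The cyclic shifts of $\Lambda$ make $\Omega^*$ a system. For a bounded sequence $(f_N)$ in $L^2(\Omega)$, we write $f^*$ for the limit of the array $(f_N^\Lambda)$. A fixed shift and its cyclic version disagree on a fraction $O(1/N)$ of the window, so this operation commutes with shifts. In particular, constant sequences embed $\Omega$ as a factor of $\Omega^*$.

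Let $d=(d_N)$ tend to infinity. An array $u$ is \emph{$d$-negligible} if, for each $\delta>0$, there are nonrandom finite sets $\mathcal C_N\subset\C^\Lambda$ with
\[
\log\#\mathcal C_N=o(d),\qquad \lim \mathbb P\{\operatorname{dist}(u_N,\mathcal C_N)>\delta\}\le\delta .
\]
It is \emph{$d$-coded} if its entries have modulus at most one and $u_N$ takes $e^{o(d)}$ values. Let $\cN_d$ be the $\sigma$-field generated by the limits of the $d$-negligible arrays. It is shift invariant and increases with $d$.

\begin{lemma}\label{lem:neg}
\emph{(a)} An array with values in nonrandom subspaces of dimension $o(d)$ is $d$-negligible. So is an array $(f_N^\Lambda)$ for which $\mu_{f_N}$ is carried by $o(d)$ of the cubes. The image of $\cK$ is contained in $\cN_d$.

\emph{(b)} Every $\cN_d$-measurable variable of modulus at most one is an $L^2$ limit of variables $u^*$ with $u$ a $d$-coded array.

\emph{(c)} If $Z_N$ are Gaussian elements of bounded variance and $\mu_{Z_N}(I_k)\le C/d$ for all $k$, then $Z^*$ is independent of $\cN_d$.
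\end{lemma}

\begin{lemma}\label{lem:blocks}
Let $0<\varepsilon<1$. There are an integer $J$, a constant $L$, disjoint symmetric sets $B_1,\dots,B_J\subset\Lambda$ depending on $N$, and sequences $d_1\le\dots\le d_J$ tending to infinity, with the following properties. Writing $w_j=\lim\sum_{k\in B_j}\sigma_k$,
\begin{enumerate}
\item[\emph{(i)}] $\sigma_k\le1/d_j$ for $k\in B_j$, and $\#B_i=o(d_j)$ for $i<j$;
\item[\emph{(ii)}] each $w_j$ is positive, and $\sum_jw_j\ge1-\varepsilon$;
\item[\emph{(iii)}] for each $j$, either $\sigma_k\ge1/(Ld_j)$ for all $k\in B_j$, or $w_j\le2\varepsilon$.
\end{enumerate}
\end{lemma}
These lemmas are proved in Appendix~\ref{app:blocks}. We call a block \emph{flat} if the first alternative in (iii) holds, and \emph{small} otherwise.

Now let $X^1,\dots,X^m$ be Gaussian elements of $\Omega$ with $\mu_{X^a}\le\sigma$. Define
\[
E_j=\bigcup_{k\in B_j}I_k,\qquad D_j^a=(\pi_{E_j}X^a)^*,\qquad \cN_j=\cN_{d_j}.
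\]
Each $D_j^a$ is a Gaussian element of $\Omega^*$. Its spectral measure is the weak limit of the restrictions of $\mu_{X^a}$ to $E_j$, so it is at most $\sigma$ and has mass at most $w_j$. Apply Lemma~\ref{lem:neg}(a), and apply Lemma~\ref{lem:neg}(c) to finite linear combinations of shifts. For each fixed $a$ we obtain
\begin{equation}\label{eq:filtration}
\begin{gathered}
D_i^a\text{ is $\cN_j$-measurable for }i<j,\\
\text{the field }(D_j^a\circ T_n)_n\text{ is independent of }\cN_j .
\end{gathered}
\end{equation}
The $m$ fields need not be jointly independent of $\cN_j$. The next two lemmas control their joint conditional law.

\begin{lemma}\label{lem:flat}
If block $j$ is flat, then conditionally on $\cN_j$ the family $(D_j^a\circ T_n)_{a,n}$ is centered Gaussian.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:flat}.
\end{proof}

\begin{lemma}\label{lem:cov}
Let $D,D'$ be Gaussian elements of a system, with spectral measures at most $\sigma$. Suppose that each of the two fields is independent of a shift invariant $\sigma$-field $\cN$. Then the spectral measure of $\E[DD'\mid\cN]$ is carried by $A$.
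\end{lemma}
\begin{proof}
See Appendix~\ref{app:cov}.
\end{proof}

Lemma~\ref{lem:flat} is the main step. We prove a conditional Stein identity by showing that its error term can be computed from a very noisy observation of the field. The error term then carries little information, and Lemma~\ref{lem:info} applies. The use of large Gaussian noise to bound the complexity of a map with small Jacobian goes back to the entropy estimates of \citet{La06}; see \citet{E18} for a related principle. Lemma~\ref{lem:cov} exploits square summability in both rows and columns, in the spirit of \citet{H91}.

\subsection{Joint Gaussianity}

Combining the blocks gives the following criterion. It does not assume ergodicity.

\begin{theorem}\label{thm:main}
Suppose that $\sigma$ satisfies \eqref{eq:H}. Let $X^1,\dots,X^m$ be Gaussian elements of one system, with spectral measures bounded by a multiple of $\sigma$. Let $S$ be a finite real linear combination of the variables $X^a\circ T_n$, and put $V=\pi_A(S^2)$. If $V$ is $\cK$-measurable, then the conditional law of $S$ given $\cK$ is $\mathrm N(0,V)$. In particular:
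\begin{enumerate}
\item[\emph{(a)}] if $A$ is countable, the $m$ fields are jointly Gaussian conditionally on $\cK$;
\item[\emph{(b)}] if the constants are the only functions in $L^2(\Omega)$ whose spectral measure is carried by $A$, the $m$ fields are jointly Gaussian.
\end{enumerate}
\end{theorem}
The proof is given in Appendix~\ref{app:main}.

\section{Application to self-joinings}\label{sec:joinings}

\subsection{Results}

The set $A(\sigma)$ belongs to the theory of nonsingular translations of measures \citep{HMP91}. We need one fact of the kind established there, and include a short proof.

\begin{lemma}\label{lem:rajchman}
If $\sigma$ is singular and $\mu$ is a finite positive measure whose Fourier coefficients vanish at infinity, then $\mu(A(\sigma))=0$.
\end{lemma}
\begin{proof}
Let $k_N$ be the uniform density on the centered cube of side $1/N$, and put $g_N=(\sigma*k_N)^{1/2}$. Then $\|g_N\|_2=1$, and $g_N\to0$ almost everywhere because $\sigma$ is singular. Hence $\hat g_N(n)\to0$ for each $n$. Both $g_N(x)^2$ and $g_N(x-t)^2$ dominate $(\rho_t*k_N)(x)$, so $\alpha(t)\le\int g_N(x)g_N(x-t)\,dx$. Therefore
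\[
\int\alpha\,d\mu\le\sum_n|\hat g_N(n)|^2|\hat\mu(n)|\longrightarrow0. \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:mixing}
Suppose that each component of a mixing stationary $\R^m$-valued field on $\Z^\nu$ is a centered Gaussian field with singular spectral measure. Then the field is Gaussian.
\end{theorem}
\begin{proof}
Let $\sigma$ be the normalized sum of the spectral measures. It is singular, and $\hat\sigma$ vanishes at infinity by mixing. Lemma~\ref{lem:rajchman} applied to $\sigma*\sigma$ gives \eqref{eq:H}. It also gives $\mu_f(A)=0$ for every $f$ of mean zero. Theorem~\ref{thm:main}(b) now applies.
\end{proof}

\begin{theorem}\label{thm:joinings}
Let $\sigma$ be a continuous symmetric probability measure on $\T$, and let $m\ge2$. Consider the self-joinings of order $m$ of the Gaussian field with spectral measure $\sigma$.
\begin{enumerate}
\item[\emph{(a)}] All ergodic ones are Gaussian if and only if $\sigma\perp\sigma*\delta_t$ for every $t\ne0$.
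\item[\emph{(b)}] All weakly mixing ones are Gaussian if and only if $\sigma\perp\sigma*\delta_t$ for all but countably many $t$.
\item[\emph{(c)}] If the field is mixing, all mixing ones are Gaussian if and only if $\sigma$ is singular.
\end{enumerate}
\end{theorem}
\begin{proof}
We first prove sufficiency. In (a) and (b), the set $A$ is countable and $\sigma*\sigma$ is continuous, so \eqref{eq:H} holds. A function with spectral measure carried by $A$ is constant, by ergodicity in (a) and by weak mixing in (b). Thus Theorem~\ref{thm:main}(b) applies. Sufficiency in (c) follows from Theorem~\ref{thm:mixing}.

For necessity it is enough to take $m=2$, since a coordinate may be repeated. We apply Proposition~\ref{prop:converse} with the following choices.

In (a), take $t\in A\setminus\{0\}$. Let $\Omega_0$ be the closure of the group $\{e_n(t):n\in\Z^\nu\}$, with Haar measure and the ergodic action $T_nz=e_n(t)z$. Let $\zeta=\operatorname{Re}z$.

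In (b), the uncountable Borel set $A$ carries a continuous symmetric probability measure. Let $\zeta$ be a Gaussian element with this spectral measure, and let $\Omega_0$ be the weakly mixing system it generates.

In (c), suppose that $\sigma$ has a nonzero absolutely continuous part with density $g$. Then $\alpha(t)\ge\int\min\{g(x),g(x-t)\}\,dx>0$ on a ball about $0$. Let $\zeta$ be a Gaussian element whose spectral measure is uniform on this ball, and let $\Omega_0$ be the mixing system it generates.

The product of $\Omega_0$ with two copies of the field is respectively ergodic, weakly mixing or mixing, and so is each of its factors.
\end{proof}

For $\nu=1$ and $m=2$, part (a) characterizes the GAG property. The structure theory of \citet{LPT00} therefore applies to every continuous spectral measure that is singular to its nonzero translates.

\subsection{An example with power law decay}

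The condition $A(\sigma)=\{0\}$ can be checked from additive relations of length four alone. Let $\nu=1$ and $0<\beta<1/8$. Take a self-similar Cantor set $K_0\subset[1,2]$ of dimension $\beta$, with its natural measure, and a Brownian motion $W$. Let $\sigma$ be the image of that measure under $W$, reduced modulo one and symmetrized. By \citet[Chapter~17]{K85}, almost surely
\[
\hat\sigma(n)=O\big(|n|^{-\beta}\sqrt{\log|n|}\big).
\]

Almost surely there is no relation $\pm W(s_1)\pm\dots\pm W(s_4)\in\Z$ with distinct $s_i\in K_0$. To see this, restrict to times separated by a fixed positive distance, and choose $\beta'$ with $4\beta<\beta'<1/2$. Take a $\delta$-net of $K_0$ with $O(\delta^{-\beta})$ points. By H\"older continuity, a relation forces, for all small $\delta$, a signed sum at four separated net points to lie within $\delta^{\beta'}$ of $\Z$. These sums are Gaussian with variances bounded above and below, so this event has probability $O(\delta^{\beta'-4\beta})\to0$.

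Suppose now that $t\ne0$ belongs to $A(\sigma)$. Since $\rho_t$ is continuous, uncountably many $x$ have both $x$ and $x-t$ in $\pm W(K_0)$ modulo one. Choose two of them, $x$ and $y$, such that $x,x-t,y,y-t$ are distinct up to sign. Then $x-(x-t)-y+(y-t)=0$ is a relation of the excluded kind. Hence $A(\sigma)=\{0\}$.

We obtain a mixing GAG automorphism whose covariances decay like a power. All high convolution powers of $\sigma$ are absolutely continuous, so its spectrum has a Lebesgue component and is not simple.

\section{Application to random waves and clipped series}\label{sec:waves}

The random wave of \citet{B77} is the smooth centered Gaussian field on $\R^\nu$, $\nu\ge2$, whose spectral measure is uniform on the unit sphere.

\begin{corollary}
Suppose that $X^1,\dots,X^m$ each have the law of the random wave, and that their joint law is invariant and ergodic under the translations of $\R^\nu$. Then they are jointly Gaussian.
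\end{corollary}
\begin{proof}
Let $S$ be a finite real linear combination of values at dyadic points. For large $k$, consider the action of $2^{-k}\Z^\nu$, with invariant $\sigma$-field $\mathcal I_k$. The spectral measure of the sampled field is uniform on a small sphere in $\T$. A sphere meets each of its nonzero translates in a null set, so $A=\{0\}$ and \eqref{eq:H} holds. Theorem~\ref{thm:main} gives $\E e^{i\theta S}=\E e^{-\theta^2V_k/2}$, where $V_k=\E[S^2\mid\mathcal I_k]$.

The $\sigma$-fields $\mathcal I_k$ decrease, and their intersection is trivial by ergodicity and the $L^2$ continuity of translations. Thus $V_k\to\E S^2$, and $S$ is Gaussian. Continuity of the fields extends this to arbitrary points.
\end{proof}

A second consequence concerns binary series obtained by thresholding. Suppose that $X$ and $Y$ are jointly mixing, and that each is a centered Gaussian series with unit variance and singular spectrum. By Theorem~\ref{thm:mixing}, the classical arcsine formula
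\[
\operatorname{Cov}(1_{\{X_0>0\}},1_{\{Y_n>0\}})=\frac1{2\pi}\arcsin\E[X_0Y_n]
\]
holds with no further assumption on the coupling. Given the marginal laws, the cross-covariances of the clipped series therefore determine the joint law of $X$ and $Y$. If they all vanish, then $X$ and $Y$ are independent.

\section{Discussion}

Overlap between a spectral measure and its translates is the only source of non-Gaussian ergodic self-joinings. The size of the set of overlapping translates decides whether weak mixing or mixing is enough to exclude them. When this set is countable, Theorem~\ref{thm:main}(a) also describes the remaining self-joinings: they are Gaussian given the Kronecker factor.

Some questions remain. We have not described all ergodic self-joinings when $A(\sigma)$ is uncountable, and Theorem~\ref{thm:main} does not apply when $\sigma*\sigma$ charges $A(\sigma)$. Our argument uses the Gaussianity of each component, so it does not identify the measures for which the Foia\c{s}--Str\u{a}til\u{a} theorem holds. It would also be useful to have a quantitative version on finite windows.

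\appendix
\section{Appendix}

\subsection{Proof of Proposition~\ref{prop:converse}}\label{app:converse}

Let $\mathcal H$ be the closed real span of the $e_n$ in $L^2(\sigma)$, and let $U_n$ be multiplication by $e_n$. For $p,q\in\mathcal H$, put
\[
\beta_t(p,q)=\int p(x)\,\overline{q(x-t)}\,d\rho_t(x).
\]
This is measurable in $t$. Since $\rho_t$ is dominated by both $\sigma$ and $\sigma*\delta_t$, we have $|\beta_t(p,q)|\le\|p\|\|q\|$. Moreover $\beta_{-t}=\overline{\beta_t}$ and $\beta_t(U_np,U_nq)=e_n(t)\beta_t(p,q)$. Hence $b(p,q)=\zeta[\,t\mapsto\beta_t(p,q)]$ is a real random variable of mean zero, and $b(U_np,U_nq)=b(p,q)\circ T_n$.

For an orthonormal basis $(f_j)$ of $\mathcal H$, the bound on $\beta_t$ gives
\[
\sum_j\E\, b(p,f_j)^2\le\|\zeta\|^2\|p\|^2,\qquad \sum_j\E\, b(f_j,q)^2\le\|\zeta\|^2\|q\|^2 .
\]
So there are random vectors $\Phi e_n$ and $\Phi'e_n$ in $\mathcal H$ such that, almost surely,
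\[
\langle\Phi e_n,e_l\rangle=b(e_n,e_l)=\langle e_n,\Phi'e_l\rangle\quad\text{for all }n,l.
\]
These identities show that $\Phi$ extends linearly to the span of the $e_n$ and has a densely defined adjoint. Thus $\Phi$ is closable. Let $\Gamma=\bar\Phi(1+\bar\Phi^*\bar\Phi)^{-1/2}$ be the bounded transform of its closure. This is a measurable random contraction that determines $\bar\Phi$, and $\Gamma\circ T_n=U_n^{-1}\Gamma U_n$. It is not almost surely constant, because $b(e_0,e_0)$ has variance $\int\alpha^2\,d\mu_\zeta>0$.

Let $X,X'$ be independent copies of the field, independent of $\Omega_0$, and define
\[
Y_n=X[\Gamma e_n]+X'[(1-\Gamma^*\Gamma)^{1/2}e_n].
\]
The equivariance of $\Gamma$ gives $Y_n=Y_0\circ T_n$ on the product system. Given $\Gamma$, the pair $(X,Y)$ is Gaussian and $Y$ has the law of $X$. So $(X,Y)$ is a self-joining. Choose $n,l$ such that $c=\langle\Gamma e_n,e_l\rangle$ is not constant. Then
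\[
\E[X_l^2Y_n^2]=1+2\E c^2>1+2(\E c)^2=1+2(\E[X_lY_n])^2,
\]
which is impossible for a Gaussian pair. \qed

\subsection{Proofs of Lemmas~\ref{lem:window} and~\ref{lem:info}}\label{app:window}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
(a) The measures $\sigma^N=\sum_k\sigma_k\delta_{k/N}$ converge weakly to $\sigma$, and $\alpha_N(t)$ is the mass of $\sigma^N\wedge(\sigma^N*\delta_{t/N})$. Suppose that $t_N/N\to x$ along a subsequence. Every weak limit point of these minima is dominated by both $\sigma$ and $\sigma*\delta_x$, so $\limsup\alpha_N(t_N)\le\alpha(x)$. The same argument shows that $\alpha$ is upper semicontinuous. Both claims follow from the compactness of $\T$. This part does not use \eqref{eq:H}.

(b) This is the large sieve argument of \citet{G67}. We have $\langle f^\Lambda,a\rangle=f[p]$ with $p=N^{-\nu}\sum_n\bar a_ne_n$, and $\int|p|^2dx=N^{-\nu}|a|^2$. The one-dimensional Sobolev inequality, applied in each coordinate, gives
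\[
\sup_{I_k}|p|^2\le CN^\nu\sum_{\beta\in\{0,1\}^\nu}N^{-2|\beta|}\int_{I_k}|\partial^\beta p|^2dx .
\]
Sum over $k$ and use Parseval's identity. This yields $\int|p|^2d\mu_f\le\tau\sum_k\sup_{I_k}|p|^2\le C\tau|a|^2$.

(c) Put $K_N(y)=\{\sin(\pi Ny)/(N\sin\pi y)\}^2$. Then
\[
\E|\langle f^\Lambda,\chi_k\rangle|^2=\int\prod_{i=1}^\nu K_N(x_i-k_i/N)\,d\mu_f(x).
\]
We have $\sum_{j=0}^{N-1}K_N(y-j/N)=1$ and $K_N(y)\le\{2N\operatorname{dist}(y,\Z)\}^{-2}$. If $x\in I_l$ with $l\in B$, and $k\notin F$, then some coordinate of $k$ is at cyclic distance more than $R$ from that of $l$. The sum of the integrand over $k\notin F$ is therefore at most $2\nu\sum_{j>R}(2j-1)^{-2}\le C/R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:info}]
By separating real and imaginary parts, we may assume that $h$ and $\psi$ are real. By Lemma~\ref{lem:window}(b), $Z^\Lambda$ is the image of a standard normal vector under a linear map of norm at most $(C\tau)^{1/2}$ into $(\R^\Lambda,|\cdot|)$. A centered $\ell$-Lipschitz function $g$ of a standard normal vector satisfies $\E e^{\lambda g}\le e^{\lambda^2\ell^2/2}$ \citep[Theorem~5.5]{BLM13}. So, for fixed $a\in\R^\Lambda$ and $\lambda\in\R$,
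\[
\E\exp\{\lambda\langle h(Z^\Lambda)-\E h(Z),a\rangle-C\tau\lambda^2|a|^2/2\}\le1 .
\]
Integrate in $a$ against the law of $\psi$. The variational inequality $\E_Qg\le\mathrm{KL}(Q,P)+\log\E_Pe^g$, with $Q$ the joint law of $(Z^\Lambda,\psi)$ and $P$ the product of its marginals, gives
\[
\lambda\,\E\langle h(Z^\Lambda)-\E h(Z),\psi\rangle\le\MI(Z^\Lambda;\psi)+C\tau\lambda^2\|\psi\|^2/2 .
\]
Optimizing over $\lambda$ proves the claim.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:neg} and~\ref{lem:blocks}}\label{app:blocks}

\begin{proof}[Proof of Lemma~\ref{lem:neg}]
(a) By Markov's inequality, $|u_N|\le M$ with probability at least $1-\delta$, for some $M$ independent of $N$. The ball of radius $M$ in a complex subspace of dimension $r$ has a $\delta$-net with at most $(1+2M/\delta)^{2r}$ points. This proves the first claim. By Lemma~\ref{lem:window}(c), the arrays in the second claim can be approximated arbitrarily well in norm by arrays of the first kind, so they are also negligible. If $f$ is an eigenfunction, then $f^\Lambda$ lies in a nonrandom one-dimensional subspace, which gives the third claim.

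(b) Such a variable can be approximated in $L^2$ by variables $g(u^{1*},\dots,u^{r*})$, where the $u^i$ are negligible and $g$ is Lipschitz with values in the unit disc. The array $u=g(u^1,\dots,u^r)$ is negligible: take for $\mathcal C_N$ the image under $g$ of a product of finite sets for the $u^i$. Replacing $u_N$ by its nearest point in $\mathcal C_N$ gives a coded array $u'$ with $\lim\|u_N-u_N'\|^2\le\delta^2+4\delta$.

(c) If $v$ is coded, then $\MI(Z_N^\Lambda;v_N)=o(d)$. Lemma~\ref{lem:info} shows that $e^{i\theta Z^*}$ and $v^*$ are uncorrelated for every $\theta\in\R$. Independence follows from (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
Arrange the cubes of positive mass in order of decreasing mass. Assign to them consecutive subintervals of $(0,1]$ of lengths $\sigma_k$, and let $q_N$ equal $\sigma_k$ on the interval assigned to $I_k$. The function $q_N$ is positive and nonincreasing. It tends to zero uniformly, since $\sigma$ is continuous.

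Call $s,s'\in(0,1)$ equivalent if $\lim q_N(s)/q_N(s')\in(0,\infty)$. By monotonicity, the classes are intervals, possibly single points. Take a finite grid dividing $(0,1)$ into pieces of length at most $\varepsilon$. The classes of the grid points, together with the gaps left by these classes, partition $(0,1)$ into finitely many intervals. Each of these is a union of classes, and each is either a single class or of length at most $\varepsilon$.

Inside each interval of positive length, choose a nondegenerate compact subinterval, so that the total length is at least $1-\varepsilon$. List these subintervals from left to right as $[a_j,b_j]$, $1\le j\le J$, and put
\[
d_j=1/q_N(a_j),\qquad B_j=\{k:q_N(b_j)\le\sigma_k\le q_N(a_j)\}.
\]
The sets $B_j$ are symmetric. For $i<j$, the points $b_i$ and $a_j$ are inequivalent, so $q_N(a_j)/q_N(b_i)\to0$. Hence the sets are disjoint, and $\#B_i\le1/q_N(b_i)=o(d_j)$. This proves (i).

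Next, $w_j\ge b_j-a_j$, which proves (ii). Since $\sum_jw_j\le1$, it also gives $w_j\le b_j-a_j+\varepsilon$. Either $a_j$ and $b_j$ are equivalent, which gives the first alternative in (iii), or $b_j-a_j\le\varepsilon$, which gives the second.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:flat}}\label{app:flat}

We drop the index $j$. Flatness and $w>0$ imply that $\#B$ is of order $d$. Fix an integer $R\ge1$, and put $F=B+\{-R,\dots,R\}^\nu$. This set is symmetric, and $\#F$ is also of order $d$, with constants depending on $R$. Let $\gamma$ be the uniform probability on $F$, and define
\[
r(t)=\gamma(F-t),\qquad P_\eta=\{t\in\Lambda:r(t)\ge\eta\}.
\]

\medskip\noindent\emph{Step 1: few translates of $F$ overlap it substantially.} We show that
\begin{equation}\label{eq:popular}
\#P_\eta=o(d)\quad\text{for every }\eta>0,\qquad \lim\,\sup_{l\ge2}\,\sup_{t}\gamma^{*l}(F-t)=0 .
\end{equation}
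The set $F$ is a union of $(2R+1)^\nu$ translates of $B$. So, for some $\eta'\in(0,1)$, each point of $P_\eta$ is within $2R$ in every coordinate of a point of
\[
P'=\{t:\#(B\cap(B+t))\ge\eta'd\}.
\]
For $t\in P'$, flatness gives
\[
\alpha_N(t)\ge c:=\eta'/L,\qquad (\sigma^N*\sigma^N)(\{t/N\})=\sum_k\sigma_k\sigma_{k-t}\ge\frac{\eta'}{L^2d}.
\]
Let $O$ be a closed neighborhood of $A_c$. By Lemma~\ref{lem:window}(a) and weak convergence,
\[
\frac{\eta'}{L^2}\lim\frac{\#P'}{d}\le\lim(\sigma^N*\sigma^N)(O)\le(\sigma*\sigma)(O).
\]
As $O$ decreases to $A_c$, the right side tends to zero by \eqref{eq:H}. This proves the first part of \eqref{eq:popular}. For the second part,
\[
\gamma^{*2}(F-t)=\sum_x\gamma(x)r(t+x)\le\eta+\#P_\eta/\#F ,
\]
and further convolution does not increase the supremum over $t$.

\medskip\noindent\emph{Step 2: the identity to be proved.} For each $a$, let $Z_N^a$ be a finite real linear combination of shifts of $\pi_EX^a$, with coefficients independent of $N$. Put $S_N=\sum_aZ_N^a$, and let $Z_N$ be one of the summands. Fix $\theta\in\R$ and a coded array $v$, and write $\varphi=\E[e^{i\theta S^*}\mid\cN]$. We will prove that
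\begin{equation}\label{eq:stein}
\Delta:=\E\big[v^*Z^*(e^{i\theta S^*}-i\theta\varphi S^*)\big]=0 .
\end{equation}
Constants $C$ below may depend on these data, and constants $C_R$ may also depend on $R$. We suppress the subscript $N$.

Put $s=\Pi_FS^\Lambda$ and $z=\Pi_FZ^\Lambda$. These vectors are real, and Lemma~\ref{lem:window}(c) gives
\begin{equation}\label{eq:leak}
\|s-S^\Lambda\|+\|z-Z^\Lambda\|\le CR^{-1/2}.
\end{equation}
Let $\kappa>0$. By Lemma~\ref{lem:neg}(b), there is a coded array $u$ with
\begin{equation}\label{eq:u}
\big\|u^*-\E[e^{i\theta s^*}\mid\cN]\big\|\le\kappa .
\end{equation}
Define $\Psi=\Pi_F\{v(e^{i\theta s}-i\theta us)\}$, and note that $\|\Psi\|\le C$. Since $\Pi_F$ is self-adjoint, \eqref{eq:leak} shows that $\E\langle\Psi,Z^\Lambda\rangle$ is within $CR^{-1/2}$ of
\[
\E\big\langle v(e^{i\theta S^\Lambda}-i\theta uS^\Lambda),Z^\Lambda\big\rangle .
\]
The variables $Z_N$ and $S_N$ are bounded in $L^4$, so we may pass to the limit in this expression. Also $\|u^*-\varphi\|\le\kappa+CR^{-1/2}$. It follows that
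\begin{equation}\label{eq:Delta}
|\Delta|\le\lim|\E\langle\Psi,Z^\Lambda\rangle|+C(\kappa+R^{-1/2}).
\end{equation}

\medskip\noindent\emph{Step 3: recovering $\Psi$ from a noisy observation.} Let $G$ be a real centered Gaussian vector, independent of $\Omega$, with covariance
\[
\E[G_nG_{n'}]=\varrho(n-n'),\qquad \varrho=\sum_k\gamma(k)\chi_k .
\]
Its entries have variance one. Let $K\ge1$, and put $y=s+KG$ and $\lambda=\theta K$. Define
\[
\widetilde\Psi=\Pi_F\{v(e^{i\theta y+\lambda^2/2}-i\theta uy)\}.
\]
With $H=e^{i\lambda G+\lambda^2/2}-1-i\lambda G$ and $b=v(e^{i\theta s}-u)$, we have
\begin{equation}\label{eq:diff}
\widetilde\Psi-\Psi=\Pi_F(ve^{i\theta s}H)+i\lambda\,\Pi_F(bG).
\end{equation}
If a centered random vector $H'$ has covariance $\sum_k\mu(k)\chi_k(n-n')$, its Fourier coefficients are uncorrelated and have variances $\mu(k)$. Hence, for a fixed vector $a$,
\begin{equation}\label{eq:mult}
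\E|\Pi_F(aH')|^2=\sum_t|\langle a,\chi_t\rangle|^2\,\mu(F-t).
\end{equation}
We apply this conditionally on $\Omega$. The vector $H$ is centered with covariance $e^{\lambda^2\varrho}-1-\lambda^2\varrho$, which corresponds to $\mu=\sum_{l\ge2}\lambda^{2l}\gamma^{*l}/l!$. By \eqref{eq:popular}, the first term of \eqref{eq:diff} tends to zero in norm, for each fixed $K$.

For the second term, the entries of $b$ have modulus at most $2$, so \eqref{eq:mult} gives
\[
\|\Pi_F(bG)\|^2\le4\eta+\|\Pi_{P_\eta}b\|^2 .
\]
The array $g=\Pi_{P_\eta}b$ is negligible, by \eqref{eq:popular} and Lemma~\ref{lem:neg}(a). Thus $g^*$ is $\cN$-measurable, while $\|\E[b^*\mid\cN]\|\le\kappa$ by \eqref{eq:u}. The product $b\bar g$ is bounded in $L^2$, and hence
\[
\lim\|g\|^2=\lim\E\langle b,g\rangle=\E\big[\E[b^*\mid\cN]\,\overline{g^*}\big]\le\kappa\lim\|g\| .
\]
So $\lim\|g\|\le\kappa$. Since $\eta$ is arbitrary, we obtain
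\begin{equation}\label{eq:recover}
\lim\|\widetilde\Psi-\Psi\|\le|\theta|K\kappa .
\end{equation}

\medskip\noindent\emph{Step 4: the observation carries little information.} The real vectors in the range of $\Pi_F$ form a space of dimension $\#F$, which contains $s$. In an orthonormal basis of this space, $G$ has independent coordinates of variance $1/\#F$. Comparing the law of $y$ given $s$ with the law of $KG$ gives
\[
\MI(Z^\Lambda;y)\le\MI(s;y)\le\frac{\#F\,\|s\|^2}{2K^2}.
\]
The vector $\widetilde\Psi$ is a function of $(y,u,v)$, and $(u,v)$ takes $e^{o(d)}$ values. Therefore
\[
\MI(Z^\Lambda;\widetilde\Psi)\le C_R\,d/K^2+o(d).
\]
Apply Lemma~\ref{lem:info} with $\tau=C/d$ and $h$ the identity. Together with \eqref{eq:Delta} and \eqref{eq:recover}, this gives
\[
|\Delta|\le\frac{C_R}{K}(1+K\kappa)+C(K\kappa+R^{-1/2}).
\]
The left side does not depend on $\kappa$, $K$ or $R$. Let $\kappa\to0$, then $K\to\infty$, and then $R\to\infty$. This proves \eqref{eq:stein}.

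\medskip\noindent\emph{Step 5: conclusion.} Sum \eqref{eq:stein} over the summands of $S_N$, and use Lemma~\ref{lem:neg}(b). We get
\[
\E[S^*e^{i\theta S^*}\mid\cN]=i\theta\,\E[(S^*)^2\mid\cN]\;\E[e^{i\theta S^*}\mid\cN].
\]
Take a regular conditional distribution of $S^*$ given $\cN$, with characteristic function $\varphi(\theta)$. Almost surely, $\varphi'(\theta)=-\theta\,\E[(S^*)^2\mid\cN]\,\varphi(\theta)$ for all rational $\theta$, and hence for all $\theta$. So $S^*$ is conditionally centered Gaussian. Applying this to the countably many linear combinations with rational coefficients proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:cov}}\label{app:cov}

We use a fact due to Foia\c{s} \citep[see][]{P23}: for $f,g\in L^4$,
\begin{equation}\label{eq:foias}
\operatorname{supp}\mu_{fg}\subset\operatorname{supp}\mu_f+\operatorname{supp}\mu_g .
\end{equation}
To verify it, let $p$ be smooth, with support disjoint from the sum. Choose smooth $p_1,p_2$, equal to one on the two supports, with $p(x+y)p_1(x)p_2(y)\equiv0$. Then
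\[
(fg)[p]=\sum_{n,k,l}\hat p(n)\hat p_1(k)\hat p_2(l)\,(f\circ T_{n+k})(g\circ T_{n+l})=0,
\]
because collecting terms produces the Fourier coefficients of $p(x+y)p_1(x)p_2(y)$.

Write $Q=\E[DD'\mid\cN]$. For $k,l,t\in\Lambda$, put
\[
q_{kl}=\E\big[\pi_{I_k}D\;\overline{\pi_{I_l}D'}\mid\cN\big],\qquad g_t=\sum_kq_{k,k-t},
\]
so that $Q=\sum_tg_t$. Cubes of zero mass contribute nothing and are omitted. Conditional expectation on $\cN$ commutes with the shifts. By \eqref{eq:foias}, the spectral measure of $g_t$ is therefore carried by $t/N+[-1/N,1/N]^\nu$. In particular, each $g_t$ is orthogonal to all but at most $5^\nu$ of the $g_{t'}$.

The field of $D'$ is independent of $\cN$. So, given $\cN$, the variables $\pi_{I_l}D'$ are orthogonal and have second moments at most $\sigma_l$. The same holds for $D$. The conditional Bessel inequality gives, almost surely,
\[
\sum_l\frac{|q_{kl}|^2}{\sigma_l}\le\sigma_k,\qquad \sum_k\frac{|q_{kl}|^2}{\sigma_k}\le\sigma_l .
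\]
By the Cauchy--Schwarz inequality,
\[
|g_t|^2\le\alpha_N(t)\sum_k|q_{k,k-t}|^2\Big(\frac1{\sigma_k}+\frac1{\sigma_{k-t}}\Big).
\]
Consequently $\sum_{t:\alpha_N(t)<c}|g_t|^2\le2c$, and so
\[
\Big\|\sum_{t:\alpha_N(t)<c}g_t\Big\|^2\le2\cdot5^\nu c .
\]
Let $O$ be an open neighborhood of $A_c$. By Lemma~\ref{lem:window}(a), for large $N$ the remaining $g_t$ have spectral measures carried by $O$. Hence $\mu_Q(\T\setminus O)\le2\cdot5^\nu c$. Letting $O$ decrease to $A_c$ gives $\mu_Q(\T\setminus A)\le2\cdot5^\nu c$, and $c>0$ is arbitrary. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}

Group the terms of $S$ by component and rescale. We may then assume that $S=X^1+\dots+X^m$ with $\mu_{X^a}\le\sigma$. Fix $\varepsilon$, take the blocks of Lemma~\ref{lem:blocks}, and define
\[
S_j=\sum_aD_j^a,\qquad Q_j=\E[S_j^2\mid\cN_j],\qquad M_j=S_j^2-Q_j,\qquad Q=\sum_jQ_j .
\]
In this proof, constants do not depend on $\varepsilon$. By \eqref{eq:filtration} and Minkowski's inequality,
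\[
\E[S_j\mid\cN_j]=0,\qquad 0\le Q_j\le m^2w_j,\qquad \|S_j\|_{L^4}\le Cw_j^{1/2}.
\]
In particular $0\le Q\le m^2$. The difference $S^*-\sum_jS_j$ is a sum of $m$ centered Gaussian variables of variance at most $\varepsilon$, so
\begin{equation}\label{eq:rem}
\Big\|S^*-\sum_jS_j\Big\|_{L^4}\le C\varepsilon^{1/2}.
\end{equation}

\medskip\noindent\emph{Step 1: $Q$ is close to $V^*$.} We apply $\pi_A$ to each term of
\[
\Big(\sum_jS_j\Big)^2=Q+2\sum_{i<j}S_iS_j+\sum_{j\text{ flat}}M_j+\sum_{j\text{ small}}M_j .
\]
Lemma~\ref{lem:cov} gives $\pi_AQ=Q$.

For $i<j$, the fields of $D_i^a$ and $D_j^b$ are independent by \eqref{eq:filtration}. The spectral measure of $D_i^aD_j^b$ is then the convolution of their spectral measures, which is at most $\sigma*\sigma$. By \eqref{eq:H}, $\pi_A(S_iS_j)=0$.

Let $j$ be flat, and put $M=D_j^aD_j^b-\E[D_j^aD_j^b\mid\cN_j]$. For a trigonometric polynomial $p=\sum_nc_ne_n$, consider the tensor
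\[
\xi=\sum_nc_n\,(D_j^a\circ T_n)\otimes(D_j^b\circ T_n),
\]
with inner products computed conditionally on $\cN_j$. Let $\xi'$ be the tensor with the two factors exchanged. By Lemma~\ref{lem:flat} and the Gaussian fourth moment formula,
\[
\E\big[|M[p]|^2\mid\cN_j\big]=\langle\xi,\xi\rangle+\langle\xi,\xi'\rangle\le2\langle\xi,\xi\rangle
=2\int|p|^2\,d(\mu_{D_j^a}*\mu_{D_j^b}).
\]
The last equality holds because each of the two fields is independent of $\cN_j$. Thus $\mu_M\le2\,\sigma*\sigma$, and summing over $a,b$ gives $\pi_AM_j=0$.

Finally, the $M_j$ are orthogonal, since $M_i$ is $\cN_j$-measurable for $i<j$. Therefore
\[
\Big\|\sum_{j\text{ small}}M_j\Big\|^2\le C\sum_{j\text{ small}}w_j^2\le C\varepsilon .
\]
The embedding of $\Omega$ in $\Omega^*$ commutes with $\pi_A$. Combining these observations with \eqref{eq:rem}, we obtain
\begin{equation}\label{eq:VQ}
\|V^*-Q\|\le C\varepsilon^{1/2}.
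\end{equation}
As $V$ does not depend on $\varepsilon$, this also shows that $0\le V\le m^2$.

\medskip\noindent\emph{Step 2: the characteristic function.} Fix $\theta\in\R$ and a $\cK$-measurable $h$ with $|h|\le1$. As in the proof of the martingale central limit theorem, put
\[
U_j=h^*\prod_{l\le j}\exp(i\theta S_l+\theta^2Q_l/2),\qquad 0\le j\le J .
\]
Then $|U_j|\le e^{\theta^2m^2/2}$. By \eqref{eq:filtration} and Lemma~\ref{lem:neg}(a), $U_{j-1}$ is $\cN_j$-measurable. If $j$ is flat, Lemma~\ref{lem:flat} gives
\[
\E[\exp(i\theta S_j+\theta^2Q_j/2)\mid\cN_j]=1 .
\]
If $j$ is small, Taylor's formula shows that this conditional expectation differs from $1$ in $L^1$ by at most $C(\E|S_j|^3+w_j^2)\le Cw_j^{3/2}$. Telescoping gives
\[
|\E U_J-\E h|\le C\sum_{j\text{ small}}w_j^{3/2}\le C\varepsilon^{1/2}.
\]
By \eqref{eq:rem} and \eqref{eq:VQ}, $\E U_J$ is within $C\varepsilon^{1/2}$ of $\E[h\,e^{i\theta S+\theta^2V/2}]$. Letting $\varepsilon\to0$, we get
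\[
\E[h\,e^{i\theta S+\theta^2V/2}]=\E h .
\]
If $V$ is $\cK$-measurable, this says that $\E[e^{i\theta S}\mid\cK]=e^{-\theta^2V/2}$, which is the main assertion.

In case (a), $V$ has a purely atomic spectral measure, so it lies in the closed span of the eigenfunctions. In case (b), $V$ is constant. Both conclusions follow, since $S$ is an arbitrary finite linear combination. \qed

\end{document}
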